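\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Samp}{\operatorname{Samp}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{Minimax estimation in arbitrary norms under a replicability constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An estimator is $\rho$-replicable if two runs with independent samples and a
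common seed return the same output with probability at least $1-\rho$. We
determine, up to universal constants and for every norm, the number of
observations needed to estimate a mean replicably with error $\eps$. It is
$\lambda/(\eps^2\rho^2)$, where $\lambda$ is the first Dirichlet eigenvalue of
the unit ball. A similar formula holds for every finite family of linear
queries at high accuracy. The lower bounds rest on an isoperimetric analogue of
the van Trees inequality. Our approach also removes the logarithmic gap in the
many-coin problem and gives the sample complexity of learning discrete and
Gaussian distributions. Lastly, we obtain the minimax rates of replicable
density estimation over Sobolev balls, and attain them without knowing the
smoothness.
\end{abstract}

\section{Introduction}

How many observations are needed when two independent studies must report
exactly the same estimate? We answer this question for mean estimation in any
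norm and for several basic problems of distribution estimation. We start with
the constraint, what is known about its cost, and the geometry behind it.

\paragraph{Replicability.}
Let $\X=(X_1,\dots,X_n)$ be an i.i.d.\ sample from an unknown law $P$ in a
class $\mathcal P$. A \emph{procedure} is a measurable function $A(\X,\zeta)$
of the sample and of an independent seed $\zeta$, with values in a standard
Borel space. Following Impagliazzo, Lei, Pitassi and Sorrell \cite{ILPS}, it is
called \emph{$\rho$-replicable} over $\mathcal P$ if
\begin{equation}\label{eq:rep}
 \P\big(A(\X,\zeta)\neq A(\X',\zeta)\big)\le\rho
 \qquad\text{for all }P\in\mathcal P,
\end{equation}
where $\X'$ is an independent copy of $\X$. Any fixed function of a
$\rho$-replicable procedure is again $\rho$-replicable. Bun et al.\ \cite{BGH}
showed that differentially private procedures can be made replicable at a
roughly quadratic cost. Banihashem et al.\ \cite{BBEGH} studied the cost of
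solving several problems replicably at once.

\paragraph{The cost of replicability in high dimension.}
The dependence on the dimension $D$ was raised as an open question in
\cite{BGH} for Gaussian means, and by Karbasi, Velegkas, Yang and Zhou
\cite{KVYZ} for testing the biases of $D$ coins. The closest work to ours is
that of Hopkins, Impagliazzo, Kane, Liu and Ye \cite{HIKLY}, who related these
questions to tilings with small surface area. They proved that a mean can be
estimated in Euclidean norm with $\Theta(D^2/(\eps^2\rho^2))$ observations and
no fewer. For the supremum norm and for the coin problem, they determined the
sample complexity up to logarithmic factors. For $\ell_p$ norms with
$2<p<\infty$, their upper bound has logarithmic factors and their lower bound
for Bernoulli vectors is stated for small $\eps$. The recent preprint
\cite{NSS} gives information-theoretic lower bounds for Euclidean and
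coordinatewise errors, in which $\rho$ enters through $1/(\rho\log(1/\rho))$
rather than $1/\rho^2$. These results leave open the exact order for the
supremum norm and for coins. They do not cover general norms, in particular the
$\ell_1$ geometry of distribution estimation.

\paragraph{Rounding and isoperimetry.}
Replicable estimators are usually built by rounding an ordinary estimator with
the help of the seed. Kindler, O'Donnell, Rao and Wigderson \cite{KORW}
constructed an optimal rounding for the cube from a squared sine density. Alon
and Klartag \cite{AK} explained this construction through Dirichlet
eigenfunctions and Cheeger's inequality, and Naor \cite{Naor} related the same
quantities to random partitions of general normed spaces. Our upper bounds use
this rounding. Our main task is to show that no procedure, of whatever form,
does better.

\paragraph{Sample complexity under replicability.}
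Throughout, $0<\rho\le 1/100$. Given a class $\mathcal P$ and a loss, we say
that a procedure is \emph{$(\eps,\rho)$-valid} if it satisfies \eqref{eq:rep}
and if, for every $P\in\mathcal P$, its loss exceeds $\eps$ with probability at
most $1/100$. The \emph{sample complexity} $n(\eps,\rho)$ is the smallest $n$
for which such a procedure exists. Our main result is that, for distributions
with covariance at most the identity and for any norm with unit ball $K$,
\[
 \frac{\lambda(K)}{1500\,\eps^2\rho^2}\le n(\eps,\rho)
 \le\left\lceil\frac{16\,\lambda(K)}{\eps^2\rho^2}\right\rceil ,
\]
where $\lambda(K)$ is the first Dirichlet eigenvalue of $K$. The lower bound
comes from an inequality that holds in any model that is Lipschitz in Hellinger
distance, which is why it also applies to linear queries and to densities. All
our results concern the number of observations. We make no claim about running
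time, which may be exponential in the dimension.

\paragraph{}
Section \ref{s:means} is about means. It introduces the geometric quantities
(Section \ref{s:geom}), states the general lower bound (Section \ref{s:lower}),
gives a matching estimator (Section \ref{s:upper}) and treats linear queries
(Section \ref{s:queries}). Section \ref{s:distr} is about distributions and
ends with an adaptive density estimator. The main proofs are in Section
\ref{s:proofs}, and two auxiliary lemmas are proved in Appendix \ref{s:app}.

We write $|\cdot|$ for the Euclidean norm, $\TV$ for the total variation
distance, and $H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$. We use the standard
bounds $\TV\le H$ and $H(P^{\otimes n},Q^{\otimes n})\le\sqrt n\,H(P,Q)$. The
letters $c$ and $C$ stand for positive constants whose value can change between
occurrences. They are universal, except in the results on densities. We write
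$u\asymp v$ when $cv\le u\le Cv$.

\section{Results for mean estimation}\label{s:means}

In this section, $\norm{\cdot}$ is a norm on $\R^D$ and $K$ is its open unit
ball.

\subsection{Cheeger constant and Dirichlet eigenvalue}\label{s:geom}

The \emph{Cheeger constant} of a nonempty open set $\Omega\subset\R^D$ is
\[
 h(\Omega)=\inf_g\frac{\int|\nabla g|}{\int|g|},
\]
where $g$ ranges over nonzero Lipschitz functions with compact support in
$\Omega$. By truncation, the inequality $\int|\nabla g|\ge h(\Omega)\int|g|$
extends to compactly supported Lipschitz functions that vanish outside
$\Omega$. We have $h(y+t\Omega)=h(\Omega)/t$ and $h(\R^D)=0$.

Let $\Psi(K)$ be the set of functions $\psi\in H^1(\R^D)$ that vanish outside
$K$ and satisfy $\int\psi^2=1$. Set
\[
 M(\psi)=\int\nabla\psi\,\nabla\psi^\top
 \qquad\text{and}\qquad
 \lambda(K)=\min_{\psi\in\Psi(K)}\tr M(\psi).
\]
Thus $\lambda(K)$ is the first Dirichlet eigenvalue of the Laplacian on $K$.
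For every bounded open convex set, in every dimension,
\begin{equation}\label{eq:buser}
 \tfrac14\,h(K)^2\le\lambda(K)\le\tfrac{\pi^2}{4}\,h(K)^2 .
\end{equation}
The first inequality is Cheeger's \cite{Cheeger} and the second is due to
Brasco \cite{Brasco}. For the box $\prod_j(-w_j,w_j)$, the minimizer and its
matrix are
\begin{equation}\label{eq:box}
 \psi(x)=\prod_{j}w_j^{-1/2}\cos\Big(\frac{\pi x_j}{2w_j}\Big)\ind_{\{|x_j|<w_j\}},
 \qquad M(\psi)=\frac{\pi^2}{4}\operatorname{diag}(w_j^{-2}).
\end{equation}
In particular, $h((-w,w)^D)\le\pi\sqrt D/w$. The elementary estimates below,
proved in Appendix \ref{s:pgeom}, are all that our examples require.

\begin{lemma}\label{l:geom}
Let $\xi$ be a standard Gaussian vector in $\R^D$.
\begin{enumerate}
\item For any norm, $\max_{|u|=1}\norm{u}\le h(K)\le 7\sqrt D\,\E\norm{\xi}$.
\item For the $\ell_p$ norm, $1\le p\le\infty$, we have
 $h(K)\ge\frac14D^{1/2+1/p}$ and $\lambda(K)\le\frac{\pi^2}{4}D^{1+2/p}$.
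\item For the norm $(\sum_ja_j^2x_j^2)^{1/2}$ with $a_j>0$, we have
 $h(K)\ge\sum_ja_j$ and $\lambda(K)\le\frac{\pi^2}{4}(\sum_ja_j)^2$.
\end{enumerate}
\end{lemma}

\subsection{Lower bound in a general model}\label{s:lower}

Consider a model $(P_\theta)_{\theta\in\Theta}$, with $\Theta\subset\R^D$, such
that
\begin{equation}\label{eq:hell}
 H(P_\theta,P_{\theta'})\le\kappa\,|\theta-\theta'|
 \qquad\text{for all }\theta,\theta'\in\Theta .
\end{equation}

\begin{theorem}\label{t:lower}
Let $\Theta$ be open and nonempty, and assume \eqref{eq:hell}. If a procedure
based on $n$ observations is $(\eps,\rho)$-valid for the loss
$\norm{A-\theta}$, then
\begin{equation}\label{eq:main}
 16\,\kappa\,\rho\sqrt n\ \ge\ \frac{h(K)}{3\eps}-h(\Theta).
\end{equation}
\end{theorem}

See Section \ref{s:plower} for the proof. Inequality \eqref{eq:main} has the
shape of the van Trees inequality \cite{GL}, with $h(\Theta)$ in place of the
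information of the prior. It is informative as soon as the parameter set is
larger than the error ball in the isoperimetric sense. No containment between
the two sets is required.

As in \cite{HIKLY}, the proof associates with each seed the regions of $\Theta$
on which one output dominates. We describe these regions by Lipschitz functions
with disjoint supports, and bound the sum of their gradients at each point.
Passing from noise stability to a gradient bound by smoothing and thresholding
is an idea from surface area testing \cite{KNOW,Neeman}. Here it yields a bound
that is linear in $\rho$ and free of the dimension.

\subsection{Optimal replicable estimator}\label{s:upper}

\subsubsection{Rounding mechanism}

We rely on correlated sampling \cite{Broder,KT,Holenstein}. A proof of the
version we need is recalled in Appendix \ref{s:psamp}.

\begin{lemma}\label{l:samp}
There are a seed $\zeta$ and a rule $\Samp$ such that, for all probability
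densities $g,g'$ on $\R^D$, the point $\Samp(g,\zeta)$ has density $g$ and
\[
 \P\big(\Samp(g,\zeta)\ne\Samp(g',\zeta)\big)\le2\,\|\sqrt g-\sqrt{g'}\|_{L^2}.
\]
\end{lemma}

We call $A^\circ$ a \emph{reference output} for $A$ if it depends only on $P$
and $\zeta$, and $\P(A\ne A^\circ)\le\rho/2$. A procedure that has a reference
output for every $P\in\mathcal P$ is $\rho$-replicable, by a union bound over
the two runs.

\begin{proposition}\label{p:round}
Let $T=T(\X)$ be a statistic in $\R^D$, let $\tau=\tau(P)\in\R^D$, and let
$\psi\in H^1(\R^D)$ satisfy $\int\psi^2=1$. Suppose that
\begin{equation}\label{eq:budget}
 \E\big[(T-\tau)^\top M(\psi)(T-\tau)\big]\le\rho^2/16 .
\end{equation}
Then $A=\Samp(\psi^2(\cdot-T),\zeta)$ has a reference output $A^\circ$ such
that $A^\circ-\tau$ has density $\psi^2$. For the function \eqref{eq:box},
condition \eqref{eq:budget} holds whenever
\begin{equation}\label{eq:boxbudget}
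 \sum_j w_j^{-2}\,\E(T_j-\tau_j)^2\le\rho^2/40 .
\end{equation}
\end{proposition}

The short proof is in Section \ref{s:pround}.

\subsubsection{Sample complexity in an arbitrary norm}

\begin{theorem}\label{t:norm}
Let $\mathcal P$ be a class of distributions on $\R^D$ with covariance matrix
at most $I_D$, containing $\mathcal N(\theta,I_D)$ for all $\theta\in\R^D$. For
every norm and every $\eps>0$, the sample complexity of estimating the mean
satisfies
\[
 \frac{\lambda(K)}{1500\,\eps^2\rho^2}\le n(\eps,\rho)
 \le\left\lceil\frac{16\,\lambda(K)}{\eps^2\rho^2}\right\rceil .
\]
\end{theorem}

\begin{corollary}\label{c:examples}
In Theorem \ref{t:norm}, $\lambda(K)\asymp D^{1+2/p}$ for the $\ell_p$ norm,
uniformly over $1\le p\le\infty$. Moreover, $\lambda(K)\asymp(\sum_ja_j)^2$ for
a weighted Euclidean norm, and $\lambda(K)\asymp d^3$ for the operator norm on
$d\times d$ matrices. For products of $D$ Bernoulli distributions and the
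$\ell_p$ norm, $n(\eps,\rho)\asymp D^{1+2/p}/(\eps^2\rho^2)$ for all
$\eps\le D^{1/p}/400$.
\end{corollary}

Both statements are proved in Section \ref{s:pnorm}. The case $p=2$ is the
result of \cite{HIKLY}. For $p=\infty$, the answer $D/(\eps^2\rho^2)$ contains
no logarithm, although the sample complexity without replicability is of order
$\log(2D)/\eps^2$ in the Gaussian model.

\subsection{Linear queries on a finite universe}\label{s:queries}

Answering $D$ linear queries about a distribution on a finite universe amounts
to estimating the mean of an arbitrary distribution $q$ on a finite set
$\mathcal X\subset\R^D$, whose points list the answers for each individual. We
assume that the affine hull of $\mathcal X$ is $\R^D$. The covariance matrix
$\Sigma_q$ is now unknown and can be far from isotropic. Define
\[
 \Lambda(\mathcal X,K)=\sup_q\ \inf_{\psi\in\Psi(K)}\tr\big(\Sigma_qM(\psi)\big).
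\]
When $\Sigma_q$ is invertible, a change of variables shows that the inner
infimum equals $\lambda(\Sigma_q^{-1/2}K)$.

\begin{theorem}\label{t:queries}
Write $\Lambda=\Lambda(\mathcal X,K)$. For all $\eps>0$, we have
$n(\eps,\rho)\le\lceil32\Lambda/(\eps^2\rho^2)\rceil$. Conversely,
\[
 n(\eps,\rho)\ge\frac{c\,\Lambda}{\eps^2\rho^2}
 \qquad\text{whenever}\qquad
 \eps\le\frac{c\sqrt\Lambda}{D\sqrt{\log(2|\mathcal X|)}} .
\]
\end{theorem}

Section \ref{s:pqueries} contains the proof. A minimax argument shows that one
rounding function serves all $q$, so that nothing is lost by not knowing the
covariance. Some restriction on $\eps$ is necessary, since no observation is
needed once $\eps$ exceeds the diameter of $\mathcal X$. We do not characterize
the low-accuracy regime for general $\mathcal X$. A high-accuracy condition also
appears in the characterization of centrally private query release by Edmonds,
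Nikolov and Ullman \cite{ENU}.

\section{Results for distribution estimation}\label{s:distr}

\subsection{Coins, discrete distributions and Gaussian distributions}

In the \emph{coin problem}, thresholds $0\le p_0<q_0\le1/2$ are given, and each
observation consists of one toss of each of $D$ independent coins with biases
$p_1,\dots,p_D$. An output $y\in\{-1,1\}^D$ is correct if $y_j=-1$ whenever
$p_j\le p_0$ and $y_j=1$ whenever $p_j\ge q_0$. As before, we ask for
$\rho$-replicability and for a correct output with probability at least
$99/100$.

\begin{theorem}\label{t:param}
\begin{enumerate}
\item The sample complexity of the coin problem is of order
 $\dfrac{D\,q_0}{(q_0-p_0)^2\rho^2}$.
\item For distributions on $k\ge2$ points, the total variation loss and
 $\eps\le c$, we have $n(\eps,\rho)\asymp\dfrac{k^2}{\eps^2\rho^2}$.
\item For nondegenerate Gaussian distributions on $\R^d$ with unrestricted mean
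 and covariance, the total variation loss and $\eps\le c$, we have
 $n(\eps,\rho)\asymp\dfrac{d^4}{\eps^2\rho^2}$.
\end{enumerate}
\end{theorem}

We prove this in Section \ref{s:pparam}. The first point closes the logarithmic
gap left in \cite{HIKLY} for the question of \cite{KVYZ}, in the model where
every coin is tossed $n$ times. In the other two, replicability squares the
number of parameters, since the unconstrained complexities are $k/\eps^2$ and
$d^2/\eps^2$.

\subsection{Lower bound over Sobolev balls}

For $j\in\Z^d$, let
$\varphi_j(x)=\cos(2\pi\langle j,x\rangle)+\sin(2\pi\langle j,x\rangle)$. These
functions are bounded by $\sqrt2$ and form an orthonormal basis of
$L^2([0,1]^d)$. Write $\theta_j(f)=\int f\varphi_j$. For $\beta,R>0$, let
$\mathcal W^\beta(R)$ be the set of densities such that
$\sum_{j\ne0}|j|_\infty^{2\beta}\theta_j(f)^2\le R^2$. For $\delta\ge0$, we use
the loss
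\[
 d_\delta(\hat f,f)=\Big(\sum_{j\ne0}|j|_\infty^{-2\delta}\,\theta_j(\hat f-f)^2\Big)^{1/2}.
\]
It is the supremum of $\int(\hat f-f)g$ over centered functions $g$ in a unit
Sobolev ball of order $\delta$, known as an adversarial loss \cite{Liang}. For
$\delta=0$ and $\int\hat f=1$, it is the $L^2$ distance. In the results on
densities, constants may depend on $d,\beta,\delta$ and $R$, but not on $n$ or
$\rho$. For $N\ge2$, set
\[
 v(N)=\begin{cases}
 N^{-\frac{\beta+\delta}{2\beta+2d}}&\text{if }\delta<d,\\
 N^{-1/2}\log N&\text{if }\delta=d,\\
 N^{-1/2}&\text{if }\delta>d.
 \end{cases}
\]

\begin{theorem}\label{t:soblower}
Let $n\rho^2\ge2$. If a procedure based on $n$ observations is
$(\eps,\rho)$-valid over $\mathcal W^\beta(R)$ for the loss $d_\delta$, then
$\eps\ge c\,v(n\rho^2)$.
\end{theorem}

The proof, in Section \ref{s:psoblower}, is an application of Theorem
\ref{t:lower}. Without constraint, the exponent in the first regime is
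$(\beta+\delta)/(2\beta+d)$ \cite{Liang}, so replicability doubles the
effective dimension. For $\delta\ne d$, the exponents are those found by
Albert, Chevallier, Laurent and Sacko \cite{ACLS} under $\alpha$-local
differential privacy, with $\rho$ in place of $\alpha$.

\subsection{Adaptive replicable projection estimator}

For $\ell\ge0$, consider the block
$\mathcal J_\ell=\{j:2^\ell\le|j|_\infty<2^{\ell+1}\}$. Its cardinality
satisfies $2\cdot2^{\ell d}\le D_\ell\le4^d2^{\ell d}$. Let
$\hat\theta_j=n^{-1}\sum_i\varphi_j(X_i)$, and put
\[
 b_\ell^2=\sum_{j\in\mathcal J_\ell}\theta_j(f)^2,\qquad
 \hat b_\ell^2=\sum_{j\in\mathcal J_\ell}\hat\theta_j^2,\qquad
 S_L=\sum_{\ell=0}^L2^{-\ell\delta}D_\ell .
\]
Given a resolution $L$, we give block $\ell\le L$ a level $\rho_\ell$ and a
rounding width $w_\ell$, namely
\begin{equation}\label{eq:alloc}
 \rho_\ell^2=\rho^2\,\frac{2^{-\ell\delta}D_\ell}{S_L},
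 \qquad
 w_\ell=\frac1{\rho_\ell}\sqrt{\frac{80D_\ell}{n}} .
\end{equation}
These levels minimize our bound on the rounding error subject to
$\sum_\ell\rho_\ell^2=\rho^2$. The technique of optimizing a budget over dyadic
Fourier blocks for an adversarial loss is used in \cite{ACLS} for privacy
levels, which add up linearly. Here the levels add up in squares, because all
the blocks are rounded jointly. Precisely, we apply Proposition \ref{p:round}
to the vector of the $\hat\theta_j$, $j\in\mathcal J_0\cup\dots\cup\mathcal J_L$,
with the function \eqref{eq:box} and width $w_\ell$ on $\mathcal J_\ell$. If
$(A_j)$ is the output, we set $\hat f_{L,\rho}=1+\sum_jA_j\varphi_j$.

\begin{proposition}\label{p:proj}
For every law on $[0,1]^d$, the estimator $\hat f_{L,\rho}$ has a reference
output $f^\circ_{L,\rho}$. If the law has a square integrable density $f$,
then, almost surely,
\[
 d_\delta(f^\circ_{L,\rho},f)\le\frac{9S_L}{\rho\sqrt n}
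 +\Big(\sum_{\ell>L}2^{-2\ell\delta}b_\ell^2\Big)^{1/2}.
\]
\end{proposition}

The resolution must itself be selected replicably. Let the seed contain a
variable $U$, uniform on $[1,2]$, and an independent rounding seed for each
$L$. With the convention $\max\emptyset=0$, define
\[
 t_\ell=\frac{14D_\ell}{\rho\sqrt n},\qquad
 \hat L=\max\{\ell\ge0:\hat b_\ell>Ut_\ell\},\qquad
 \hat f=\hat f_{\hat L,\rho/2}.
\]
The maximum is finite since $\hat b_\ell\le\sqrt{2D_\ell}$.

\begin{theorem}\label{t:adapt}
Let $n\rho^2\ge2$. The estimator $\hat f$ is $\rho$-replicable over all laws on
$[0,1]^d$. For all $\beta,R>0$ and all $f\in\mathcal W^\beta(R)$, it satisfies
$d_\delta(\hat f,f)\le C\,v(n\rho^2)$ with probability at least $1-\rho/2$.
\end{theorem}

Both results are proved in Section \ref{s:padapt}. Together with Theorem
\ref{t:soblower}, they show that $v(n\rho^2)$ is the minimax rate, including
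its logarithm at $\delta=d$. Since $\hat f$ uses neither $\beta$ nor $R$,
adaptation costs only a constant factor.

\section{Main proofs}\label{s:proofs}

\subsection{Proof of Theorem \ref{t:lower}}\label{s:plower}

For a value $z$ of the seed and an output $y$, define
\[
 \pi_{z,y}(\theta)=\P_\theta\big(A(\X,z)=y\big),\qquad
 G_{z,y}=\min\big\{1,(4\pi_{z,y}-2)_+\big\}.
\]
Let $m_z=\sup_y\pi_{z,y}$, $G_z=\sum_yG_{z,y}$ and $B_z=\ind_{\{m_z<3/4\}}$.
The function $(z,\theta)\mapsto m_z(\theta)$ is measurable. Indeed, it is the
limit of the largest probability of a cell along a refining sequence of finite
partitions that separates the outputs.

\begin{lemma}\label{l:cells}
Let $\Theta$ be an open set or a closed box, assume \eqref{eq:hell}, and let
$A$ be $\rho$-replicable over the model.
\begin{enumerate}
\item For each $z$, the functions $G_{z,y}$ are Lipschitz, at most one of them
 is nonzero at any point, and only countably many are not identically zero.
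 Moreover, $\sum_y|\nabla G_{z,y}|\le4\kappa\sqrt n\,B_z$ almost everywhere.
\item For each $\theta$, we have $\E\,G_\zeta(\theta)\ge1-2\rho$ and
 $\E\,B_\zeta(\theta)\le4\rho$.
\item For each $z$, each $\theta$ and each measurable set $E$ of outputs,
 $\sum_{y\in E}G_{z,y}(\theta)\le2\,\P_\theta(A(\X,z)\in E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:hell},
$\TV(P_\theta^{\otimes n},P_{\theta'}^{\otimes n})\le\kappa\sqrt n\,|\theta-\theta'|$.
Hence $G_{z,y}$ is $4\kappa\sqrt n$-Lipschitz. For fixed $z$, the sets
$\{G_{z,y}>0\}=\{\pi_{z,y}>1/2\}$ are disjoint and open in $\Theta$, so only
countably many are nonempty. The gradient of a Lipschitz function vanishes
almost everywhere on a level set. Thus $\nabla G_{z,y}=0$ almost everywhere
outside $\{1/2<\pi_{z,y}<3/4\}$. On that set, $m_z=\pi_{z,y}<3/4$. This proves
the first point.

Given $\zeta=z$, two independent runs agree with probability at most
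$m_z(\theta)$. Therefore \eqref{eq:rep} gives $\E[1-m_\zeta(\theta)]\le\rho$.
Since $G_z=\min\{1,(4m_z-2)_+\}$, we have $1-G_z\le2(1-m_z)$. We also have
$B_z\le4(1-m_z)$, and the second point follows.

In the third point, the left-hand side is at most $1$. It is nonzero only if
some $y\in E$ has probability greater than $1/2$.
\end{proof}

Let $\eta\ge0$ be a Lipschitz function with compact support in $\Theta$ and
$\int\eta=1$. Fix $z$, and put
\[
 \chi_y(\theta)=\min\big\{1,(2-\norm{y-\theta}/\eps)_+\big\},\qquad
 g_y=\eta\,\chi_y\,G_{z,y},\qquad
 e_z(\theta)=\P_\theta\big(\norm{A(\X,z)-\theta}>\eps\big).
\]
The function $g_y$ is Lipschitz on $\R^D$ and vanishes outside $y+2\eps K$.
Consequently,
\begin{equation}\label{eq:cheegery}
 \frac{h(K)}{2\eps}\sum_y\int g_y\le\sum_y\int|\nabla g_y| .
\end{equation}
By the third point of Lemma \ref{l:cells},
\begin{equation}\label{eq:wrong}
 \sum_yG_{z,y}(\theta)\ind_{\{\norm{y-\theta}>\eps\}}\le2e_z(\theta).
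\end{equation}
As $\chi_y(\theta)=1$ when $\norm{y-\theta}\le\eps$, it follows that
$\sum_yg_y\ge\eta\,(G_z-2e_z)$.

By the first point of Lemma \ref{l:geom}, the norm is $h(K)$-Lipschitz. Hence
$|\nabla\chi_y|\le(h(K)/\eps)\ind_{\{\norm{y-\theta}>\eps\}}$ almost
everywhere. The product rule, Lemma \ref{l:cells} and \eqref{eq:wrong} give
\[
 \sum_y|\nabla g_y|\le|\nabla\eta|+4\kappa\sqrt n\,\eta B_z+\frac{2h(K)}{\eps}\,\eta\,e_z
 \qquad\text{almost everywhere}.
\]
Inserting these two bounds in \eqref{eq:cheegery}, we obtain, for every $z$,
\[
 \frac{h(K)}{\eps}\int\eta\Big(\frac{G_z}{2}-3e_z\Big)
 \le\int|\nabla\eta|+4\kappa\sqrt n\int\eta B_z .
\]
We now average over the seed. Validity gives $\E\,e_\zeta(\theta)\le1/100$, so
the second point of Lemma \ref{l:cells} yields
\[
 \frac{h(K)}{\eps}\Big(\frac12-\rho-\frac3{100}\Big)
 \le\int|\nabla\eta|+16\kappa\rho\sqrt n .
\]
The bracket is larger than $1/3$. The infimum of $\int|\nabla\eta|$ over the
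admissible functions $\eta$ is $h(\Theta)$, which proves \eqref{eq:main}.

\subsection{Proof of Proposition \ref{p:round}}\label{s:pround}

Take $A^\circ=\Samp(\psi^2(\cdot-\tau),\zeta)$. For $u\in\R^D$,
\[
 \big\||\psi|(\cdot-u)-|\psi|\big\|_{L^2}^2
 \le\|\psi(\cdot-u)-\psi\|_{L^2}^2
 \le\int\langle u,\nabla\psi\rangle^2=u^\top M(\psi)u .
\]
Lemma \ref{l:samp}, applied conditionally on $\X$, and Jensen's inequality give
\[
 \P(A\ne A^\circ)\le2\Big(\E\big[(T-\tau)^\top M(\psi)(T-\tau)\big]\Big)^{1/2}\le\rho/2 .
\]
The last claim follows from \eqref{eq:box} and $4\pi^2<40$.

\subsection{Proofs of Theorem \ref{t:norm} and Corollary \ref{c:examples}}\label{s:pnorm}

The model $\mathcal N(\theta,I_D)$, $\theta\in\R^D$, satisfies \eqref{eq:hell}
with $\kappa=1/2$, and $h(\R^D)=0$. Theorem \ref{t:lower} and \eqref{eq:buser}
give
\[
 n\ge\frac{h(K)^2}{576\,\eps^2\rho^2}\ge\frac{\lambda(K)}{144\pi^2\eps^2\rho^2},
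\]
and $144\pi^2<1500$.

For the upper bound, let $T$ be the empirical mean, $\tau$ the true mean, and
$\psi\in\Psi(\eps K)$ a minimizer. If $\Sigma\preceq I_D$ is the covariance
matrix, the left-hand side of \eqref{eq:budget} equals
$\tr(\Sigma M(\psi))/n\le\lambda(K)/(n\eps^2)$. Proposition \ref{p:round} thus
applies once $n\ge16\lambda(K)/(\eps^2\rho^2)$. The reference output lies in
$\tau+\eps K$, so the error exceeds $\eps$ with probability at most $\rho/2$.

In the corollary, the first two estimates follow from Lemma \ref{l:geom} and
\eqref{eq:buser}. For the operator norm, $D=d^2$ and $K$ is contained in the
Euclidean ball of radius $\sqrt d$. Hence $h(K)\ge d^{3/2}$, by the third point
of the lemma. Conversely, $\E\norm{\xi}\le2\sqrt d$, and the first point gives
$h(K)\le14d^{3/2}$.

Bernoulli products have covariance at most $I_D$, so the upper bound applies to
them. With biases in $\Theta=(1/4,3/4)^D$, they satisfy \eqref{eq:hell} with
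$\kappa=\sqrt2$, and $h(\Theta)\le4\pi\sqrt D$. For $\eps\le D^{1/p}/400$,
Theorem \ref{t:lower} gives
\[
 16\sqrt2\,\rho\sqrt n\ge\frac{D^{1/2+1/p}}{12\eps}-4\pi\sqrt D
 \ge\frac{D^{1/2+1/p}}{24\eps}.
\]

\subsection{Proof of Theorem \ref{t:queries}}\label{s:pqueries}

\paragraph{Upper bound.}
Let $\mathcal M$ be the convex hull of $\{M(\psi):\psi\in\Psi(K)\}$. The map
$(q,M)\mapsto\tr(\Sigma_qM)$ is continuous and linear in $M$. It is concave in
$q$, since $M$ is positive semidefinite. As $q$ ranges over a compact simplex,
Sion's minimax theorem \cite{Sion} gives
\[
 \inf_{M\in\mathcal M}\sup_q\tr(\Sigma_qM)=\sup_q\inf_{M\in\mathcal M}\tr(\Sigma_qM)=\Lambda .
\]
Note that $\Lambda>0$, because the uniform distribution on $\mathcal X$ has an
invertible covariance matrix. Choose a convex combination
$M=\sum_it_iM(\psi_i)$ with $\sup_q\tr(\Sigma_qM)\le2\Lambda$, and set
$\psi=(\sum_it_i\psi_i^2)^{1/2}\in\Psi(K)$. By the Cauchy--Schwarz inequality,
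$\langle u,\nabla\psi\rangle^2\le\sum_it_i\langle u,\nabla\psi_i\rangle^2$
almost everywhere, so $M(\psi)\preceq M$. We conclude as in Section
\ref{s:pnorm}, using the function $\eps^{-D/2}\psi(\cdot/\eps)$.

\paragraph{Lower bound.}
Choose $q_0$ such that $\inf_\psi\tr(\Sigma_{q_0}M(\psi))\ge\Lambda/2$. Write
$\bar x=(1,x)$ and $N_q=\sum_xq(x)\bar x\bar x^\top$. The vectors $\bar x$ span
$\R^{D+1}$. By the Kiefer--Wolfowitz theorem \cite{KW}, there is therefore a
distribution $q_1$ on $\mathcal X$ with $N_{q_1}$ invertible and
$\bar x^\top N_{q_1}^{-1}\bar x\le D+1$ for all $x\in\mathcal X$.

Let $q=(q_0+q_1)/2$, with mean $\mu$ and covariance $\Sigma$. Then
$N_q\succeq N_{q_1}/2$, so $\Sigma$ is invertible. The vectors
$z_x=\Sigma^{-1/2}(x-\mu)$ satisfy
\[
 1+|z_x|^2=\bar x^\top N_q^{-1}\bar x\le2(D+1),
 \qquad\text{hence}\qquad|z_x|^2\le3D .
\]
Moreover, $\Sigma\succeq\Sigma_{q_0}/2$. Thus $K'=\Sigma^{-1/2}K$ has
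$\lambda(K')\ge\Lambda/4$, and $h(K')\ge\sqrt\Lambda/\pi$ by \eqref{eq:buser}.

Consider the model
\[
 P_\theta(x)=q(x)\big(1+\langle\theta,z_x\rangle\big),\qquad
 \Theta=\Big\{\theta:\ 2\max_x|\langle\theta,z_x\rangle|<1\Big\}.
\]
Under $q$, the vector $z_x$ is centered with identity covariance. Hence
$P_\theta$ is a distribution with mean $\mu+\Sigma^{1/2}\theta$, and
\[
 H^2(P_\theta,P_{\theta'})\le\frac12\sum_xq(x)\langle\theta-\theta',z_x\rangle^2
 =\frac12|\theta-\theta'|^2 .
\]
The set $\Theta$ is the unit ball of a norm. The first point of Lemma
\ref{l:geom} and the usual bound on a maximum of Gaussian variables give
\[
 h(\Theta)\le14\sqrt D\,\sqrt{3D}\,\sqrt{2\log(2|\mathcal X|)}
 \le35D\sqrt{\log(2|\mathcal X|)} .
\]
If $A$ is valid for the mean, then $\Sigma^{-1/2}(A-\mu)$ is valid for $\theta$
in the norm with unit ball $K'$. Theorem \ref{t:lower} yields
\[
 8\sqrt2\,\rho\sqrt n\ge\frac{\sqrt\Lambda}{3\pi\eps}-35D\sqrt{\log(2|\mathcal X|)} .
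\]
In the stated range of $\eps$, the second term on the right is at most half of
the first.

\subsection{Proof of Theorem \ref{t:param}}\label{s:pparam}

\paragraph{Coins.}
Let $a=\sqrt{q_0}-\sqrt{p_0}$, so that $a^{-2}\asymp q_0/(q_0-p_0)^2$.

For the upper bound, let $T_j$ be the square root of the empirical frequency of
coin $j$, and let $\tau_j=\sqrt{p_j}$. The inequality
$(\sqrt u-\sqrt p)^2\le(u-p)^2/p$ gives $\E(T_j-\tau_j)^2\le1/n$, and this
bound is trivial when $p_j=0$. With $w_j=a/2$, condition \eqref{eq:boxbudget}
holds for $n\ge160D/(a^2\rho^2)$. Each coordinate of the reference output is at
distance less than $a/2$ from $\tau_j$. Comparing it with
$(\sqrt{p_0}+\sqrt{q_0})/2$ therefore gives a correct answer.

For the lower bound, take $p_j=\theta_j^2$ with $\theta$ in the box
$\Theta=[\sqrt{p_0},\sqrt{q_0}]^D$. The map $t\mapsto\sqrt{1-t^2}$ is
$1$-Lipschitz for $t^2\le1/2$, so \eqref{eq:hell} holds with $\kappa=\sqrt2$.
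With the notation of Lemma \ref{l:cells}, put $F_{z,j}=\sum_yy_jG_{z,y}$, and
let $e_z(\theta)$ be the probability of an incorrect output given $\zeta=z$.
By the third point of that lemma,
\[
 F_{z,j}\ge G_z-4e_z\ \text{ on }\{\theta_j=\sqrt{q_0}\},\qquad
 F_{z,j}\le-(G_z-4e_z)\ \text{ on }\{\theta_j=\sqrt{p_0}\}.
\]
Let $\vartheta$ be uniform on $\Theta$ and independent of $\zeta$. Integrating
along the $j$-th direction and averaging over the seed, we get
\[
 \E\,|\partial_jF_{\zeta,j}(\vartheta)|\ge\frac2a\Big(1-2\rho-\frac4{100}\Big)\ge\frac1a .
\]
On the other hand,
$\sum_j|\partial_jF_{z,j}|\le\sqrt D\sum_y|\nabla G_{z,y}|\le4\sqrt{2nD}\,B_z$
almost everywhere. Hence $D/a\le16\rho\sqrt{2nD}$, that is,
$n\ge D/(512a^2\rho^2)$.

\paragraph{Discrete distributions.}
Let $T$ be the vector of empirical frequencies and let $\tau=p$. Then
$\sum_j\E(T_j-\tau_j)^2\le1/n$. With $w_j=\eps/k$, condition
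\eqref{eq:boxbudget} holds for $n\ge40k^2/(\eps^2\rho^2)$. The reference output
is within $\eps$ of $p$ in $\ell_1$. A nearest probability vector in $\ell_1$,
chosen by a fixed rule, is then within $\eps$ of $p$ in total variation.

Conversely, let $D=\lfloor k/2\rfloor$ and $\Theta=(-1/2,1/2)^D$. Give the
points $2j-1$ and $2j$ the masses $(1+\theta_j)/(2D)$ and $(1-\theta_j)/(2D)$.
Then \eqref{eq:hell} holds with $\kappa=(2D)^{-1/2}$, and
$h(\Theta)\le2\pi\sqrt D$. If $\TV(\hat p,P_\theta)\le\eps$, the vector with
coordinates $D(\hat p(2j-1)-\hat p(2j))$ is within $2D\eps$ of $\theta$ in
$\ell_1$. For $\eps\le1/400$, Theorem \ref{t:lower} and Lemma \ref{l:geom} give
\[
 16\rho\sqrt{\frac n{2D}}\ge\frac{\sqrt D}{24\eps}-2\pi\sqrt D\ge\frac{\sqrt D}{48\eps}.
\]

\paragraph{Gaussian distributions.}
For a sample of size $s\ge d+1$, let $\hat P_s$ be the Gaussian law with the
empirical mean $\hat\mu$ and the empirical covariance $\hat\Sigma$. We claim
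that
\begin{equation}\label{eq:mle}
 \E\,H^2(\hat P_s,P)\le Cd^2/s .
\end{equation}
By affine equivariance, we may assume $P=\mathcal N(0,I_d)$. If the Frobenius
norm $\|\hat\Sigma-I_d\|_F$ is at most $1/2$, then $H^2$ is bounded by the
Kullback--Leibler divergence, itself at most
$(|\hat\mu|^2+\|\hat\Sigma-I_d\|_F^2)/2$. Otherwise,
$H^2\le2\le8\|\hat\Sigma-I_d\|_F^2$. Since
$\E[|\hat\mu|^2+\|\hat\Sigma-I_d\|_F^2]\le Cd^2/s$, the claim follows.

By \eqref{eq:mle} and Markov's inequality, there is $m\asymp d^2/\eps^2$ such
that $\P(\TV(\hat P_m,P)>\eps)\le1/200$. The procedure draws a synthetic sample
$\Samp(\hat P_n^{\otimes m},\zeta)$ in $\R^{dm}$ and returns the Gaussian law
fitted to it. By Lemma \ref{l:samp}, the synthetic sample differs from
$\Samp(P^{\otimes m},\zeta)$ with probability at most
\[
 2\sqrt m\,\E\,H(\hat P_n,P)\le C\sqrt{md^2/n}.
\]
This is at most $\rho/2$ for some $n\asymp md^2/\rho^2$. The law fitted to
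$\Samp(P^{\otimes m},\zeta)$ is then a reference output with the distribution
of $\hat P_m$, so the procedure is valid.

For the lower bound, identify the symmetric matrices, with the Frobenius norm,
with $\R^D$ for $D=d(d+1)/2$. Let $P_\theta=\mathcal N(0,I_d+\theta)$ and
$\Theta=\{\|\theta\|_{\rm op}<1/2\}$. On this convex set, the Fisher
information in any unit direction is at most $2$, so \eqref{eq:hell} holds with
$\kappa=1/\sqrt2$. Lemma \ref{l:geom} gives $h(\Theta)\le C\sqrt{Dd}\le CD$. By
Theorem 1.1 of \cite{DMR}, positive definite matrices $\Sigma_1,\Sigma_2$
satisfy
\[
 \TV\big(\mathcal N(0,\Sigma_1),\mathcal N(0,\Sigma_2)\big)
 \ge\frac1{100}\min\big\{1,\|\Sigma_1^{-1/2}\Sigma_2\Sigma_1^{-1/2}-I_d\|_F\big\}.
\]
Hence
$\TV(P_\theta,P_{\theta'})\ge\frac1{100}\min\{1,\frac23\|\theta-\theta'\|_F\}$
on $\Theta$. Given a valid output, let $\hat\theta$ be the first point of a
fixed dense sequence in $\Theta$ whose law is within $2\eps$ of that output,
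and let $\hat\theta=0$ if there is none. For $\eps<1/300$, we obtain
$\|\hat\theta-\theta\|_F\le450\eps$ with probability at least $99/100$. The
Euclidean unit ball has Cheeger constant at least $D$, so Theorem \ref{t:lower}
gives $8\sqrt2\,\rho\sqrt n\ge D/(1350\eps)-CD$. For $\eps\le c$, it follows
that $n\ge cD^2/(\eps^2\rho^2)$.

\subsection{Proof of Theorem \ref{t:soblower}}\label{s:psoblower}

Let $N=n\rho^2$ and $J=\lceil N^{1/(2\beta+2d)}\rceil$. All the sums below run
over the $D\asymp J^d$ indices such that $0<|j|_\infty\le J$. Consider the
densities $f_\theta=1+\sum_j\theta_j\varphi_j$, where $\theta$ belongs to the
open unit ball $\Theta$ of the norm
\[
 \norm{\theta}_\Theta=2\Big\|\sum_j\theta_j\varphi_j\Big\|_\infty
 +\frac1R\Big(\sum_j|j|_\infty^{2\beta}\theta_j^2\Big)^{1/2}.
\]
These densities lie in $\mathcal W^\beta(R)$ and are bounded below by $1/2$.
Thus \eqref{eq:hell} holds with $\kappa=1/\sqrt2$.

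By Bernstein's inequality, the supremum of $|\sum_j\xi_j\varphi_j|$ is at most
twice its maximum over a grid of $(CJ)^d$ points. Its value at each point is
the modulus of a centered Gaussian variable with variance at most $2D$.
Therefore
\[
 \E\norm{\xi}_\Theta\le C\sqrt{D\log(2J)}+J^\beta\sqrt D/R\le CJ^{\beta+d/2}.
\]
Lemma \ref{l:geom} now gives $h(\Theta)\le CJ^{\beta+d}\le C\sqrt N$.

The coefficients of a valid estimator form a valid estimator of $\theta$ for
the norm $(\sum_j|j|_\infty^{-2\delta}u_j^2)^{1/2}$. By Theorem \ref{t:lower}
and the third point of Lemma \ref{l:geom},
\[
 \frac1{3\eps}\sum_j|j|_\infty^{-\delta}\le8\sqrt{2N}+h(\Theta)\le C\sqrt N .
\]
The sum on the left is of order $J^{d-\delta}$, $\log(2J)$ or $1$, according as
$\delta<d$, $\delta=d$ or $\delta>d$. In each case, $\eps\ge c\,v(N)$.

\subsection{Proofs of Proposition \ref{p:proj} and Theorem \ref{t:adapt}}\label{s:padapt}

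For an arbitrary law, let $\theta_j=\E\varphi_j(X_1)$, and define $b_\ell$ from
these coefficients. We have $\E(\hat\theta_j-\theta_j)^2\le2/n$. By
\eqref{eq:alloc},
\[
 \sum_{\ell\le L}\frac{2D_\ell}{n\,w_\ell^2}=\sum_{\ell\le L}\frac{\rho_\ell^2}{40}=\frac{\rho^2}{40},
\]
which gives \eqref{eq:boxbudget}. On $\mathcal J_\ell$, the coefficients of the
reference output are within $w_\ell$ of the $\theta_j$. The blocks $\ell\le L$
thus contribute at most
\[
 \sum_{\ell\le L}2^{-2\ell\delta}D_\ell w_\ell^2=\frac{80S_L^2}{n\rho^2}
\]
to its squared loss. The other blocks contribute at most
$\sum_{\ell>L}2^{-2\ell\delta}b_\ell^2$. This proves Proposition \ref{p:proj}.

\paragraph{Replicability of the adaptive estimator.}
Let $L^\circ=\max\{\ell\ge0:b_\ell>Ut_\ell\}$, which depends only on $U$ and on
the law of the data. If $\hat L\ne L^\circ$, then $Ut_\ell$ lies between
$b_\ell$ and $\hat b_\ell$ for some $\ell$. Since
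$\E|\hat b_\ell-b_\ell|\le\sqrt{2D_\ell/n}$ and $D_\ell\ge2^{\ell+1}$,
\[
 \P(\hat L\ne L^\circ)\le\sum_{\ell\ge0}\frac{\E|\hat b_\ell-b_\ell|}{t_\ell}
 \le\frac{\rho}{14}\sum_{\ell\ge0}2^{-\ell/2}\le\frac\rho4 .
\]
Conditionally on $U$, Proposition \ref{p:proj} at level $\rho/2$ shows that
$\hat f_{L^\circ,\rho/2}$ differs from $f^\circ=f^\circ_{L^\circ,\rho/2}$ with
probability at most $\rho/4$. Hence $f^\circ$ is a reference output for
$\hat f$, and $\hat f$ is $\rho$-replicable.

\paragraph{Error of the reference output.}
Let $f\in\mathcal W^\beta(R)$ and $N=n\rho^2$. Let $L^*$ be the smallest
$\ell\ge0$ such that $2^{\ell(\beta+d)}\ge\sqrt N$. We have
$b_\ell\le R2^{-\ell\beta}$. If $L^\circ>0$, then $t_{L^\circ}<b_{L^\circ}$,
which implies $28\cdot2^{L^\circ(\beta+d)}<R\sqrt N$. In all cases,
$L^\circ\le L^*+C$, and so $S_{L^\circ}\le CS_{L^*}$.

For $\ell>L^\circ$, the definition of $L^\circ$ gives $b_\ell\le2t_\ell$.
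Therefore
\[
 \Big(\sum_{L^\circ<\ell\le L^*}2^{-2\ell\delta}b_\ell^2\Big)^{1/2}
 \le\sum_{\ell\le L^*}2^{1-\ell\delta}t_\ell=\frac{28S_{L^*}}{\sqrt N}.
\]
For the remaining blocks, the Sobolev condition gives
\[
 \Big(\sum_{\ell>L^*}2^{-2\ell\delta}b_\ell^2\Big)^{1/2}
 \le R\,2^{-L^*(\beta+\delta)}\le\frac{R\,2^{L^*(d-\delta)}}{\sqrt N}
 \le\frac{R\,S_{L^*}}{\sqrt N}.
\]
Proposition \ref{p:proj} now yields $d_\delta(f^\circ,f)\le CS_{L^*}/\sqrt N$.
Finally, $2^{L^*}\asymp N^{1/(2\beta+2d)}$, and $S_{L^*}$ is of order
$2^{L^*(d-\delta)}$, $L^*+1$ or $1$ in the three regimes. The bound is thus at
most $Cv(N)$. Since $\hat f=f^\circ$ with probability at least $1-\rho/2$,
Theorem \ref{t:adapt} follows.

\appendix
\section{Complementary proofs}\label{s:app}

\subsection{Proof of Lemma \ref{l:geom}}\label{s:pgeom}

Suppose that a Lipschitz vector field $V$ satisfies $|V|\le1$ and
$\operatorname{div}V\ge t$ almost everywhere on $K$. For $g$ Lipschitz with
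compact support in $K$, integration by parts gives
\[
 t\int|g|\le\int|g|\operatorname{div}V=-\int\langle\nabla|g|,V\rangle\le\int|\nabla g| .
\]
Hence $h(K)\ge t$. All three lower bounds follow from this remark.

\begin{enumerate}
\item Let $s=\max_{|u|=1}\norm{u}$. By duality, there is a vector $v$ with
 $|v|=s$ and $|\langle v,x\rangle|\le\norm{x}$ for all $x$. The field
 $V(x)=\langle v,x\rangle v/s$ shows that $h(K)\ge s$. We also have
 $\E\norm{\xi}\ge\E|\langle v,\xi\rangle|=s\sqrt{2/\pi}$.

 Let $\gamma$ be the density of $\sigma\xi$, where $\sigma=1/(2\E\norm{\xi})$,
 and put $g(x)=\gamma(x)(1-\norm{x})_+$. Then
 $\int g\ge1-\sigma\E\norm{\xi}=1/2$ and $\int|\nabla g|\le\sqrt D/\sigma+s$.
 Thus $h(K)\le(4\sqrt D+\sqrt{2\pi})\E\norm{\xi}\le7\sqrt D\,\E\norm{\xi}$.

\item Let $t=(2/D)^{1/p}$. At every point of $K$, at least $D/2$ coordinates
 have modulus less than $t$. The field
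 $V_j(x)=D^{-1/2}\max\{-1,\min\{1,x_j/t\}\}$ has divergence at least
 $\sqrt D/(2t)\ge D^{1/2+1/p}/4$ almost everywhere on $K$. For the upper bound,
 $K$ contains the box with $w_j=D^{-1/p}$, and we apply \eqref{eq:box}.

\item Use the field $V_j(x)=a_jx_j$ for the lower bound. For the upper bound,
 $K$ contains the box with $w_j^{-2}=a_j\sum_ia_i$, and we apply
 \eqref{eq:box}.
\end{enumerate}

\subsection{Proof of Lemma \ref{l:samp}}\label{s:psamp}

Let $\zeta$ be a Poisson process of points $(y,u,t)$ in
$\R^D\times(0,\infty)^2$ with Lebesgue intensity. Among the points with
$u<g(y)$, take the one with the smallest $t$, and let $\Samp(g,\zeta)$ be its
component $y$. The region under the graph of $g$ has volume one. This point
therefore exists almost surely, and $y$ has density $g$.

Consider the point with the smallest $t$ under the graph of $\max(g,g')$. If it
also lies under the graph of $\min(g,g')$, the two outputs coincide. Hence they
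differ with probability at most
\[
 \frac{\int|g-g'|}{\int\max(g,g')}\le\int|g-g'|\le2\,\|\sqrt g-\sqrt{g'}\|_{L^2},
\]
where the last step is the Cauchy--Schwarz inequality.

\end{document}
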